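\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,mathtools}
\usepackage{enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand\B{\mathbb{B}}
\newcommand\C{\mathbb{C}}
\newcommand\CP{\mathbb{CP}}
\newcommand\D{\mathbb{D}}
\newcommand\R{\mathbb{R}}
\newcommand\Fcal{\mathcal{F}}
\newcommand\dbar{\bar\partial}
\newcommand\I{\mathrm{i}}
\newcommand\ddb{\mathrm{i}\partial\bar\partial}
\newcommand\re{\operatorname{Re}}
\newcommand\capa{\operatorname{cap}}

\begin{document}

\title{The covering tubes of a foliation by curves are Stein}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the covering tubes of a holomorphic foliation by curves on a
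compact K\"ahler manifold are Stein, unless all leaves are rational. This
follows from a converse to a theorem of Yamaguchi: a holomorphic family of
discs and planes over a Stein manifold, containing at least one disc, has
Stein total space whenever its fibrewise Poincar\'e metric is
plurisubharmonic. The family need not be locally trivial, and the metric
need not be continuous. As applications, we solve the local Steinness problem
for such families and extend the uniformising coordinate of a leaf to a
function which is locally injective on every fibre of its covering tube.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Covering tubes were introduced by Ilyashenko \cite{Il72,Il98} in order to
understand how the uniformisation of a leaf of a holomorphic foliation
depends on the leaf. Let $\Fcal$ be a foliation by curves, possibly singular,
on a complex manifold $X$, and let $T$ be a polydisc embedded in the regular
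part of $\Fcal$ as a transversal. The universal coverings of the leaves
through the points $t\in T$, with base points $t$, form the fibres of a space
\begin{equation}\label{eq:tube}
	\pi:U_T\longrightarrow T,
\end{equation}
called the {\em covering tube} over $T$. Ilyashenko proved that $U_T$ is a
Stein manifold when $X$ is Stein. By the work of Yamaguchi \cite{Ya81} and
Kizuka \cite{Ki95}, this implies that the Poincar\'e metric of the leaves
varies plurisubharmonically.

Brunella \cite{Br03a,Br03b,Br10} constructed the covering tubes when $X$ is a
compact K\"ahler manifold. (For a singular foliation, his leaves are
completed at the so-called vanishing ends. We follow this convention.) He
proved that the Poincar\'e metric still varies plurisubharmonically. In place
of Steinness, his proof uses a convexity property of $U_T$ over analytic
discs in $T$. The question whether $U_T$ is Stein was left open and, to our
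knowledge, has remained so. The answer was known to be affirmative when all
fibres of \eqref{eq:tube} are planes \cite{Br10}, and for smooth fibrations
by curves of genus at least two, where it follows from the simultaneous
uniformisation theorem of Bers \cite{Be60}; see also Ohsawa \cite{Oh96}.
We settle the question in general.

\begin{theorem}\label{th:main}
Let $\Fcal$ be a holomorphic foliation by curves, with arbitrary
singularities, on a compact connected K\"ahler manifold. If not all leaves of
$\Fcal$ are rational, then every covering tube $U_T$ is a Stein manifold.
\end{theorem}

Here a leaf is called rational if its universal covering is $\CP^1$, so the
hypothesis is necessary. Theorem \ref{th:main} is a leafwise analogue of the
Shafarevich conjecture on the holomorphic convexity of universal coverings,
to which a counterexample has recently been announced \cite{OA26}.

The theorem is a consequence of a criterion in which no foliation appears.
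By a {\em family of discs and planes} we mean a surjective holomorphic
submersion $\pi:U\to T$ of connected complex manifolds such that each fibre
$U_t=\pi^{-1}(t)$ is biholomorphic to the unit disc $\D$ or to $\C$. A
{\em fibred chart} on $U$ is a holomorphic chart $(t,z)$ in which
$\pi(t,z)=t$. A conformal pseudometric on the fibres has the form
$e^{\psi(t,z)}|dz|$ in such a chart. We call it {\em plurisubharmonic} if all
its local weights $\psi$ are plurisubharmonic. The {\em fibrewise Poincar\'e
metric} equals $|d\zeta|/(1-|\zeta|^2)$ on the discs and zero on the planes.

\begin{theorem}\label{th:criterion}
Let $\pi:U\to T$ be a family of discs and planes over a Stein manifold $T$,
and assume that at least one fibre is a disc. Then $U$ is Stein if and only
if the fibrewise Poincar\'e metric is plurisubharmonic.
\end{theorem}

Necessity is the theorem of Yamaguchi and Kizuka: if a Stein manifold is
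submersed onto a polydisc with connected one dimensional fibres, then the
fibrewise Poincar\'e metric is plurisubharmonic or identically zero (see
\cite{Ya81,Ki95} and \cite[Sect.\ 2]{Br10}). Our contribution is the
converse. Some fibre must be assumed to be a disc, as is shown by the
complement of the graph of $t\mapsto\bar t$ in $\D\times\CP^1$.

The starting point of the proof is an idea of Forstneri\v c
\cite[Sect.\ 2]{Fo25}, who showed that the universal family of punctured
compact Riemann surfaces is Stein. He patches functions which are strongly
subharmonic on the fibres by a partition of unity on the base, and corrects
the remaining directions by a function pulled back from the base. In our
setting, this produces a strongly plurisubharmonic function near any compact
subset of $U$; see Lemma \ref{lem:strong}. The ends of the fibres are
controlled in \cite{Fo25} by a Stein neighbourhood of the punctures. Our
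fibres have no given compactification, and we use instead the fibrewise
distance $\rho$ from a section, which is plurisubharmonic by Proposition
\ref{prop:distance}.

The main difficulty is that $\rho$ need not be an exhaustion, even locally
over $T$. It vanishes on the planes, which may be dense in $U$, and its
sublevel sets may run off to infinity wherever the Poincar\'e metric is
discontinuous. However, this happens only over a set of small capacity. After
deleting a polynomial lemniscate from the base, $\rho$ and Lemma
\ref{lem:strong} yield Stein domains which fill out $U$ well enough to solve
a $\dbar$-equation on $U$. The solution spreads $U$ over a Stein manifold
(Sect.\ \ref{sec:affine}), and the proof is completed by Oka's theorem on
Riemann domains (Sect.\ \ref{sec:Levi}).

We turn to some applications. The total space of a holomorphic fibre bundle
with Stein base and Stein fibre need not be Stein (Skoda \cite{Sk77}), but it
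is Stein if the fibre has dimension one (Mok \cite{Mo81}). An increasing
union of Stein manifolds may also fail to be Stein (Forn\ae ss \cite{Fs76}).
Neither kind of failure occurs in the following situation, where local
triviality is not assumed.

\begin{corollary}\label{cor:local}
Let $\pi:U\to T$ be a family of discs and planes over a Stein manifold, with
at least one fibre a disc. Each of the following conditions implies that $U$
is Stein.
\begin{enumerate}[\rm (a)]
\item Every point of $T$ has a neighbourhood whose preimage is Stein.
\item $U$ is an increasing union of Stein open subsets whose intersections
with the fibres are connected or empty.
\end{enumerate}
\end{corollary}

\begin{proof}
In case (a), the Poincar\'e metric is plurisubharmonic by the theorem of
Yamaguchi and Kizuka. In case (b), it is the decreasing limit of the
Poincar\'e metrics of the given subsets, to which that theorem applies
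locally over the base. Now use Theorem \ref{th:criterion}.
\end{proof}

Glutsyuk \cite{Gl02} found algebraic foliations whose covering tubes admit no
fibre preserving holomorphic embedding in $T\times\CP^1$. Thus the leaves
cannot always be uniformised simultaneously. The obstruction disappears if
one asks only for local injectivity.

\begin{corollary}\label{cor:uniformisation}
Let $U_T$ be as in Theorem \ref{th:main}. Every biholomorphic map of a fibre
of $U_T$ onto $\D$ or $\C$ extends to a holomorphic function $g$ on $U_T$
such that $(\pi,g):U_T\to T\times\C$ is locally biholomorphic.
\end{corollary}

This is proved in Sect.\ \ref{sec:proof}. Our argument depends on the
uniqueness of geodesics in the fibres, and it does not answer the following
question.

\begin{problem}
In Theorem \ref{th:main}, replace the universal coverings of the leaves by
their holonomy coverings. Is the resulting tube holomorphically convex?
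\end{problem}

\section{Proof of Theorems \ref{th:main} and \ref{th:criterion}}
\label{sec:proof}

From now on, $\pi:U\to T$ is a family of discs and planes with the following
property.
\begin{itemize}
\item[(P)] Some fibre is a disc, and the fibrewise Poincar\'e metric is
plurisubharmonic.
\end{itemize}
The proof divides into two parts, which are established in Sects.\
\ref{sec:affine} and \ref{sec:Levi}, respectively.

\begin{theorem}\label{th:immersion}
Assume that {\rm (P)} holds and $T$ is a pseudoconvex domain in $\C^m$. Then
there are a holomorphic line bundle $L\to T$ and a fibre preserving locally
biholomorphic map $U\to L$.
\end{theorem}

\begin{theorem}\label{th:Levi}
Assume that {\rm (P)} holds, $T$ is a ball in $\C^m$, and $\pi$ has a
holomorphic section. If there is a locally biholomorphic map
$(\pi,g):U\to T\times\C$, then $U$ is Stein.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{th:criterion}]
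We must show that (P) implies that $U$ is Stein. Embed $T$ as a closed
submanifold of some $\C^m$. It is a holomorphic retract of a pseudoconvex
domain in $\C^m$ \cite{DG60,Si76}. The pullback of the family by the
retraction satisfies (P) and contains $U$ as a closed submanifold. We may
therefore assume that $T$ is a pseudoconvex domain.

By Theorem \ref{th:immersion}, $U$ is an unramified Riemann domain over the
total space of a line bundle on $T$, which is a Stein manifold. By Theorem
\ref{th:Levi}, applied over small balls in $T$, this Riemann domain is
locally Stein. A locally Stein unramified Riemann domain over a Stein
manifold is Stein (Docquier and Grauert \cite{DG60}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main} and Corollary
\ref{cor:uniformisation}]
Under the hypotheses of the theorem, Brunella proved the following facts; see
\cite[Sects.\ 4, 6 and 8]{Br10}.
\begin{enumerate}[\rm (i)]
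\item $U_T$ is a complex manifold, and \eqref{eq:tube} is a family of discs
and planes with a holomorphic section $s$.
\item If some fibre is a disc, the fibrewise Poincar\'e metric on $U_T$ is
plurisubharmonic.
\item If all fibres are planes, $U_T$ is isomorphic to $T\times\C$ over $T$.
\end{enumerate}
Both assertions are clear in case (iii). In case (ii), $U_T$ is Stein by
Theorem \ref{th:criterion}. Since line bundles on a polydisc are trivial,
Theorem \ref{th:immersion} gives a local biholomorphism
$(\pi,g_0):U_T\to T\times\C$. Let $\zeta$ be a uniformising coordinate of the
fibre over $t_0$. By Cartan's extension theorem, a branch of
$\log(d\zeta/dg_0)$ on this fibre extends to a holomorphic function $h$ on
$U_T$. Take for $g$ the fibrewise primitive of $e^h dg_0$ which equals
$\zeta(s(t_0))$ along $s$.
\end{proof}

We now set up the notation for the remaining sections. Write
$\D_r=\{z\in\C:|z|<r\}$, so that $\D_\infty=\C$. A {\em marking} over a
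domain $B\subset T$ consists of a holomorphic section $s:B\to U$ and a
nowhere vanishing holomorphic vector field $\mathsf v$ along $s$ which is
tangent to the fibres. Markings exist locally. Given a marking, for each
$t\in B$ there are a unique $R(t)\in(0,\infty]$ and a unique biholomorphic map
\[
	f_t:U_t\to\D_{R(t)},\qquad f_t(s(t))=0,\quad df_t(\mathsf v(t))=1 .
\]
Let $f$ be the function on $\pi^{-1}(B)$ which equals $f_t$ on $U_t$. It is
usually not even continuous. Functions on the base will be identified with
their pullbacks. Put
\begin{equation}\label{eq:notation}
	u=-\log R,\qquad F=e^u f,\qquad \rho=\operatorname{artanh}|F| .
\end{equation}
Then $\rho$ is the fibrewise Poincar\'e distance from $s$, and $e^u$ is the
Poincar\'e length of $\mathsf v$. By (P) and the connectedness of $U$, the
function $u$ is plurisubharmonic and not identically $-\infty$. The planes
lie over the null set $\{u=-\infty\}$.

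\begin{lemma}\label{lem:chart}
Let $t_0\in B$ and $r<R(t_0)$. There is a fibred chart $(t,z)$ with range
$B_0\times\D_r$, where $B_0$ is a neighbourhood of $t_0$, in which
$z=f_{t_0}$ over $t_0$, the section $s$ is given by $z=0$, and
$\mathsf v=\partial/\partial z$. If $K\subset U$ is compact and
$|f_{t_0}|<r'<r$ on $K\cap U_{t_0}$, then $K\cap U_t$ lies in the part
$\{|z|<r'\}$ of the chart for all $t$ near $t_0$.
\end{lemma}

\begin{proof}
The fibre $U_{t_0}$ has a Stein neighbourhood (Siu \cite{Si76}), to which
$f_{t_0}$ extends as a holomorphic function $z$. We normalise $z$ along $s$
by an affine change with coefficients holomorphic in $t$. The map $(\pi,z)$
is injective and has maximal rank on the compact disc $\{|f_{t_0}|\le r\}$,
so it is biholomorphic on a neighbourhood of this disc. The last assertion
follows from the compactness of $K$.
\end{proof}

We call these {\em marked charts centred at $t_0$}. They cover $\pi^{-1}(B)$.
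We say that $t_j\to t_0$ {\em tamely} if $t_j\to t_0$ and
$u(t_j)\to u(t_0)$. If $u(t_0)=-\infty$, every sequence converging to $t_0$
does so tamely, since $u$ is upper semicontinuous.

\begin{lemma}\label{lem:tame}
If $t_j\to t_0$ tamely, then $f(t_j,z)\to z$ locally uniformly in each marked
chart centred at $t_0$.
\end{lemma}

\begin{proof}
The functions $f(t_j,\cdot)$ are univalent and normalised at $0$, so they
form a normal family by Koebe's theorem. The transition map between two
marked charts centred at $t_0$ tends to the identity as $t\to t_0$. Letting
$r\to R(t_0)$ and taking a diagonal subsequence, we see that any limit
function extends to a univalent map $h:\D_{R(t_0)}\to\C$ with $h(0)=0$,
$h'(0)=1$ and $|h|\le\lim R(t_j)=R(t_0)$. If $R(t_0)<\infty$, then $h(z)=z$
by the Schwarz lemma. If $R(t_0)=\infty$, the same holds because univalent
entire functions are affine.
\end{proof}

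In particular, $f(p)$ depends continuously on the pair $(p,u(\pi(p)))$, so
$f$ is a Borel function. The next lemma adapts the construction in
\cite[proof of Theorem 2.1]{Fo25}.

\begin{lemma}\label{lem:strong}
If $T$ is Stein and $K\subset U$ is compact, there is a smooth function on
$U$ which is strongly plurisubharmonic near $K$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:chart}, $\pi(K)$ is covered by the bases $B_i$ of finitely
many fibred charts $B_i\times\D_{r_i}$ such that
$K\cap\pi^{-1}(B_i)\subset\{|z_i|<r_i'\}$ for some $r_i'<r_i$. Multiply
$|z_i|^2$ by a cutoff function of $z_i$ which equals one on $\D_{r_i'}$ and
has compact support in $\D_{r_i}$. Extension by zero gives a smooth function
$\theta_i$ on $\pi^{-1}(B_i)$. Choose smooth functions $\chi_i\ge0$ with
compact supports in $B_i$ and with sum one on $\pi(K)$. They are constant on
the fibres, so the Levi form of $\sum\chi_i\theta_i$ is positive on
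$\ker d\pi$ at each point of $K$. If $\tau$ is smooth and strongly
plurisubharmonic on $T$, the Levi form of $\tau\circ\pi$ is semipositive with
kernel $\ker d\pi$. By compactness, $\sum\chi_i\theta_i+C\,\tau\circ\pi$ has
the required property for large $C$.
\end{proof}

\section{Fibrewise distance functions}\label{sec:distance}

Fix a marking over $B$. A plurisubharmonic pseudometric $\lambda=e^\psi|dz|$
on the fibres over $B$ will be called {\em admissible} if, for every
$t_0\in B$, either $\lambda$ vanishes identically on $U_{t_0}$ or the
following two conditions hold:
\begin{itemize}
\item $\lambda$ is a continuous, positive and complete metric on $U_{t_0}$;
\item $\psi(p_j)\to\psi(p)$ whenever $p_j\to p\in U_{t_0}$ and
$\pi(p_j)\to t_0$ tamely.
\end{itemize}
The Poincar\'e metric has weight $u+\log|f_z|-\log(1-|F|^2)$, so it is
admissible by Lemma \ref{lem:tame}. A second example will appear in Sect.\
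\ref{sec:Levi}. For $p\in U_t$, let $\rho_\lambda(p)$ be the infimum of the
$\lambda$-lengths of piecewise smooth paths in $U_t$ from $s(t)$ to $p$.

\begin{proposition}\label{prop:distance}
Let $\lambda$ be admissible.
\begin{enumerate}[\rm (a)]
\item The function $\log\rho_\lambda$ is plurisubharmonic on $\pi^{-1}(B)$.
In particular, $\rho_\lambda$ is plurisubharmonic and locally bounded.
\item Suppose that $\lambda$ does not vanish on $U_{t_0}$, that
$\pi(p_j)\to t_0$ tamely, and that $\rho_\lambda(p_j)$ is bounded. Then $p_j$
has a subsequence which converges in $U$.
\end{enumerate}
\end{proposition}

We begin with the smooth case. Related second variation formulas for closed
geodesics were given by Axelsson and Schumacher \cite{AS12}.

\begin{lemma}\label{lem:smooth}
Let $\psi$ be smooth and plurisubharmonic on $B_0\times\D_r$, and suppose
that the metrics $e^{\psi(t,\cdot)}|dz|$ are complete. If $D(t,z)$ is the
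distance from $0$ to $z$ in the metric with parameter $t$, then $\log D$ is
plurisubharmonic.
\end{lemma}

\begin{proof}
The metrics have nonpositive curvature. By the Cartan--Hadamard theorem and
the implicit function theorem, the geodesic from $0$ to $z$ is unique and
depends smoothly on $(t,z)$. It suffices to show that $\log D$ is subharmonic
along any holomorphic curve $\xi\mapsto(t(\xi),z(\xi))$ with $z(\xi)\ne0$.
Replace $\psi$ by the plurisubharmonic function
$(\xi,z)\mapsto\psi(t(\xi),z(\xi)z)+\log|z(\xi)|$. Then $D=D(\xi)$ is the
length of a geodesic $c(\xi,x)$, $x\in[0,1]$, with the fixed ends $0$ and $1$.

A prime will denote the total derivative in $x$. The function $\psi$ and its
partial derivatives are evaluated at $(\xi,c(\xi,x))$. The geodesic equation
and the constancy of speed read
\begin{equation}\label{eq:geodesic}
	2\psi_z=(1/c')',\qquad \log D=\psi+\log|c'| .
\end{equation}
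Set $\alpha=c_\xi/c'$, $\beta=c_{\bar\xi}/c'$ and $\nu=\alpha-\bar\beta$.
These functions vanish at $x=0$ and $x=1$. Differentiating the second
equation in \eqref{eq:geodesic} with respect to $\bar\xi$ and using the first
one, we get
\begin{equation}\label{eq:first}
	(\log D)_{\bar\xi}=\psi_{\bar\xi}+\tfrac12(\beta+\bar\alpha)' .
\end{equation}
Next, differentiate the first equation with respect to $\bar\xi$, subtract
$\beta$ times its derivative in $x$, and multiply by $c'/2$. The terms with
$\psi_{zz}$ cancel, and we obtain
\begin{equation}\label{eq:Jacobi}
	\psi_{z\bar\xi}\,c'+\psi_{z\bar z}|c'|^2\bar\nu=-\tfrac12\beta'' .
\end{equation}
Integration of \eqref{eq:first} gives
$(\log D)_{\bar\xi}=\int_0^1\psi_{\bar\xi}\,dx$. Therefore
\[
	(\log D)_{\xi\bar\xi}
	=\int_0^1\big(\psi_{\xi\bar\xi}+\psi_{z\bar\xi}\,c'\alpha
		+\psi_{\bar z\bar\xi}\,\overline{c'}\,\bar\beta\big)dx
	=\int_0^1\big(\psi_{\xi\bar\xi}+\psi_{z\bar\xi}\,c'\nu
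		+(\psi_{\bar\xi})'\bar\beta\big)dx .
\]
Let $\mathcal L\ge0$ be the Levi form of $\psi$ on the vector $(1,\nu c')$.
By the conjugate of \eqref{eq:Jacobi}, the first two terms of the last
integrand add up to $\mathcal L+\frac12\bar\beta''\bar\nu$. By
\eqref{eq:first}, the third term equals $-\frac12(\beta+\bar\alpha)''\bar\beta$.
Integrating by parts and using $\bar\nu=\bar\alpha-\beta$, we find that
\[
	(\log D)_{\xi\bar\xi}=\int_0^1\big(\mathcal L+|\beta'|^2\big)dx\ge0 .
	\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:distance}]
Suppose that $\lambda$ does not vanish on $U_{t_0}$, and let $C>0$. By
completeness, there are a marked chart $B_0\times\D_r$ centred at $t_0$ and a
radius $r'<r$ such that the circle $\{|z|=r'\}$ in $U_{t_0}$ has distance
greater than $2C$ from $0$. If $t_j\to t_0$ tamely, then
$\psi(t_j,\cdot)\to\psi(t_0,\cdot)$ uniformly on $\overline\D_{r'}$. Hence,
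for large $j$,
\begin{equation}\label{eq:exit}
	\text{every path in $U_{t_j}$ which starts at $s(t_j)$ and leaves
	$\D_{r'}$ has length $>C$.}
\end{equation}
This proves (b).

To prove (a), note that $\rho_\lambda$ is upper semicontinuous. Indeed, a
path in a fibre lies in a marked chart, and the length of its copy in a
nearby fibre is upper semicontinuous in $t$ by Fatou's lemma. It is thus
enough to check, for each holomorphic disc $\xi\mapsto p(\xi)$, that
$\log\rho_\lambda(p(\xi))$ satisfies the submean value inequality on some
arbitrarily small circles centred at $0$. Let $p_0=p(0)\in U_{t_0}$. We may
assume that $\rho_\lambda(p_0)>0$, so $\lambda$ does not vanish on $U_{t_0}$.
Choose the chart and $r'$ as above, with $C=\rho_\lambda(p_0)+1$.

Fix $r''\in(r',r)$ and a smooth subharmonic function $w\ge0$ on $\D_{r''}$
such that $w=0$ on $\overline\D_{r'}$ and $e^w|dz|$ is complete. After
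shrinking $B_0$, convolution gives smooth plurisubharmonic functions $\psi_k$
decreasing to $\psi$ near $\overline B_0\times\overline\D_{r''}$. The
distance functions of the metrics $e^{\psi_k+w}|dz|$ decrease to the distance
function $D$ of $e^{\psi+w}|dz|$. By Lemma \ref{lem:smooth}, $\log D$ is
plurisubharmonic.

If $p_j\to p_0$ and $\pi(p_j)\to t_0$ tamely, then $\rho_\lambda(p_j)<C$ for
large $j$, and \eqref{eq:exit} shows that $D(p_j)=\rho_\lambda(p_j)$. Since
$u$ is upper semicontinuous, it follows that there is an $\epsilon>0$ such
that $D=\rho_\lambda$ at all points near $p_0$ where
\begin{equation}\label{eq:fine}
	e^{u}\ge e^{u(t_0)}-\epsilon .
\end{equation}
The open set of those $\xi$ for which \eqref{eq:fine} fails at $p(\xi)$ is
thin at $0$. Such a set misses arbitrarily small circles centred at $0$; see
\cite[Sect.\ 5.4]{Ra95}. On these circles and at their centre, $\rho_\lambda$
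agrees with $D$. The submean value inequality follows.
\end{proof}

\section{Fibrewise affine structures}\label{sec:affine}

In this section $T$ is a pseudoconvex domain in $\C^m$. We write
$\partial_j=\partial/\partial t_j$ and $\dbar_j=\partial/\partial\bar t_j$.

A {\em fibrewise connection} $\Gamma$ assigns a function to each fibred
chart, with the transformation law of $g_{zz}/g_z$. That is,
$\Gamma^{(z)}=\Gamma^{(w)}w_z+w_{zz}/w_z$ under a change of the fibre
coordinate. The difference of two connections is a $1$-form $\gamma\,dz$ on
the fibres. We identify it with the form
$\gamma\,dz\wedge dt_1\wedge\dots\wedge dt_m$ on $U$. In the same way,
$\dbar\Gamma$ is a well defined $\dbar$-closed current of bidegree $(m+1,1)$
if $\Gamma$ is locally integrable. For a $1$-form on the fibres, the
integrals of $|\gamma|^2$ over $U_t$ and over $U$ are taken with respect to
Lebesgue measure in $z$ and in $(t,z)$, respectively. They do not depend on
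the choice of $z$.

A marking over $B$ defines the connection $f_{zz}/f_z$. It is holomorphic on
each fibre, and locally bounded by Koebe's theorem. We shall correct it to a
holomorphic connection. The following estimate is a nonsmooth version of
Yamaguchi's variation formula for the Robin constant \cite{Ya81}. We denote
by $u_{j\bar j}\in L^1_{\rm loc}(B)$ the density of the absolutely continuous
part of the measure $\partial_j\dbar_j u$.

\begin{proposition}\label{prop:estimate}
We have $\dbar(f_{zz}/f_z)=\sum_{j=1}^m\eta_j\,d\bar t_j$, where the $\eta_j$
are locally integrable $1$-forms on the fibres which satisfy
\[
	\int_{U_t}|\eta_j|^2e^{-4\rho}\le 2\pi\,u_{j\bar j}(t)
	\quad\text{for almost every } t\in B .
\]
\end{proposition}

\begin{proof}
We work in a marked chart $B_0\times\D_r$ and write
\[
	f=ze^{A},\qquad A=\sum_{k\ge1}A_k(t)z^k,\qquad
	\ell:=\log|F|=u+\log|z|+\re A .
\]
The function $A$ is locally bounded by Koebe's theorem. We have
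$\ell=\Phi(\log\rho)$, where $\Phi(y)=\log\tanh e^y$. Note that $\Phi'>0$ and
$\Phi''(y)=-e^{2y}\kappa(e^y)$, where
\[
	\kappa(x)=-\frac1x\,\frac{d}{dx}\,\frac{2x}{\sinh2x}
\]
is continuous on $[0,\infty)$. For $\epsilon>0$, the function
$y=\log(\rho+\epsilon)$ is plurisubharmonic and locally bounded by
Proposition \ref{prop:distance}. Hence it belongs to $W^{1,2}_{\rm loc}$, and
by mollifying it we get
\[
	\ddb\,\Phi(y)\ge\Phi''(y)\,\I\partial y\wedge\dbar y
	=-\kappa(\rho+\epsilon)\,\I\partial\rho\wedge\dbar\rho .
\]
As $\epsilon\to0$, this gives the inequality of currents
\begin{equation}\label{eq:current}
	\ddb\ell+\kappa(\rho)\,\I\partial\rho\wedge\dbar\rho\ge0 .
\end{equation}
The second term is locally integrable. Thus $\ddb\ell$ and $\ddb\re A$ have
measure coefficients. In particular, $\re A\in W^{1,1}_{\rm loc}$.

For any $r'<r$, the coefficient $A_k(t)$ is the integral of
$2z^{-k}\re A(t,z)$ against a smooth radial probability density with compact
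support in $\{r'<|z|<r\}$. It follows that, on compact subsets of $B_0$, the
$L^1$ norm of $dA_k$ and the mass of $\partial_j\dbar_jA_k$ are
$O((r')^{-k})$. We may therefore differentiate the series for $A$, and take
absolutely continuous parts, term by term. Fix $j$. For almost every $t$ we
obtain the following.
\begin{itemize}
\item The functions $a=\partial_jA$ and $b=\dbar_jA$ are holomorphic in $z$
and vanish at $z=0$.
\item The density $h$ of the absolutely continuous part of
$\partial_j\dbar_j\ell$ is harmonic in $z$, and $h(t,0)=u_{j\bar j}(t)$.
\end{itemize}
Away from $z=0$ we have
\[
	\ell_z=\frac{f_z}{2f},\qquad \ell_{z\bar z}=0,\qquad
	\dbar_j\ell_z=\frac{b_z}{2},\qquad
	\partial_j\ell=\partial_ju+\frac{a+\bar b}{2}.
\]
The absolutely continuous part of \eqref{eq:current} is a semipositive form
almost everywhere. Evaluate it on the vector
$\partial/\partial t_j-(\partial_j\ell/\ell_z)\,\partial/\partial z$. This
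vector is annihilated by $\partial\ell$, and hence by $\partial\rho$, since
$\rho=\operatorname{artanh}e^\ell$. The result is
\begin{equation}\label{eq:Levi}
	h\ge\re\Big[\frac{f\,b_z}{f_z}\big(2\partial_ju+a+\bar b\big)\Big].
\end{equation}
For almost every $t$, this holds for all $z\in\D_r$ by continuity.

The function $b=\dbar_jf/f$ does not depend on the chart, since $f$ is
holomorphic on the fibres. By Lemma \ref{lem:chart}, applied to an exhaustion
by compact sets, there are countably many marked charts such that every
compact subset of a fibre lies in one of them. Hence, for almost every $t$,
the map $F:U_t\to\D$ is biholomorphic and $b=\sum_{k\ge1}b_kF^k$ on all of
$U_t$. Moreover, we may average \eqref{eq:Levi} over the circle $\{|F|=x\}$,
for any $x<1$, in a chart containing the disc $\{|F|\le x\}$. The function
$fb_z/f_z=\sum kb_kF^k$ vanishes at the centre, and $2\partial_ju+a$ is
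holomorphic on this disc. So only the term with $\bar b$ contributes, and we
get $u_{j\bar j}(t)\ge\sum k|b_k|^2x^{2k}$. Letting $x\to1$ gives
\begin{equation}\label{eq:Yamaguchi}
	\sum_{k\ge1}k|b_k|^2\le u_{j\bar j}(t).
\end{equation}

Finally, $\dbar_j\log f_z=(fb)_z/f_z=\sum(k+1)b_kF^k$, and therefore
\[
	\eta_j\,dz=\sum_{k\ge1} k(k+1)b_kF^{k-1}dF .
\]
Since $e^{-4\rho}\le(\cosh\rho)^{-4}=(1-|F|^2)^2$, integration in the
coordinate $F$ yields
\[
	\int_{U_t}|\eta_j|^2e^{-4\rho}\le
	2\pi\sum_{k\ge1}\frac{k(k+1)}{k+2}\,|b_k|^2 .
\]
The proposition now follows from \eqref{eq:Yamaguchi}.
\end{proof}

We shall use the following four results. Here $\B\subset\C^m$ is a ball, and
$\capa$ is the Monge--Amp\`ere capacity relative to $\B$. It is monotone and
subadditive.

\begin{enumerate}[\rm (A)]
\item (Bedford and Taylor \cite{BT82}.) A plurisubharmonic function, not
identically $-\infty$, on a ball contained in $\B$ is finite and continuous
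when restricted to the complement of a suitable open set of arbitrarily small
capacity.
\item (Alexander and Taylor \cite{AT84}.) For each $n$ there is an
$\epsilon>0$ with the following property. If $E\subset\B$ is compact and
$\capa E<\epsilon$, there are an integer $N\ge1$ and a polynomial $P$ of
degree at most $N$ such that $\max_{\overline\B}|P|=1$ and $|P|<e^{-nN}$
on $E$.
\item (B\l ocki and Ko\l odziej \cite{BK07}.) Let $\sigma$ be a locally
bounded plurisubharmonic function on a manifold with a Hermitian form
$\omega$. On any relatively compact open subset, $\sigma$ is the decreasing
limit of smooth functions $\sigma_k$ with $\ddb\sigma_k\ge-\epsilon_k\omega$,
where $\epsilon_k\searrow0$.
\item (H\"ormander's estimate; see Demailly \cite{De82}.) Let $W$ be a Stein
manifold of dimension $m+1$ with a K\"ahler form $\omega$, and let $\phi$ be
a plurisubharmonic function with $\ddb\phi\ge\omega$. For each $\dbar$-closed
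$(m+1,1)$-form $\eta$ there is a solution of $\dbar\gamma=\eta$ with
$\int_W|\gamma|_\omega^2e^{-\phi}dV_\omega\le
\int_W|\eta|_\omega^2e^{-\phi}dV_\omega$, provided that the right hand side
is finite.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{th:immersion}]
Choose a locally finite cover of $T$ by balls $B_i\Subset T$, each with a
marking defined on a slightly larger ball $B_i'\Subset T$. Let $u_i$, $F_i$,
$\rho_i$ be the functions \eqref{eq:notation} of the $i$-th marking, and let
$\Gamma_i$ be its connection. By the triangle inequality,
\begin{equation}\label{eq:overlap}
	|\rho_i-\rho_k|\le\rho_k\circ s_i\le C_{ik}
	\quad\text{over } B_i\cap B_k ,
\end{equation}
where $C_{ik}<\infty$ by upper semicontinuity.

\smallskip
{\em Step 1: A global weight.} We patch the functions $\rho_i$ in the manner
of Stehl\'e \cite{St75}. Choose a smooth function $\kappa_i\le0$ on $B_i$
which tends to $-\infty$ at the boundary. By \eqref{eq:overlap}, the $i$-th
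term can realise $\max_k(\rho_k+\kappa_k)$ only over a compact subset $S_i$
of $B_i$. Let $\tau_0$ be a smooth plurisubharmonic function on $T$ whose
Levi form is so large that $\kappa_i+\tau_0$ is plurisubharmonic near $S_i$
for each $i$. Then
\[
	\sigma=\max_k(\rho_k+\kappa_k)+\tau_0
\]
is a locally bounded plurisubharmonic function on $U$, and $\sigma-\rho_i$ is
bounded on $\pi^{-1}(B_i)$ for each $i$.

\smallskip
{\em Step 2: An approximate connection.} Let $\{\chi_i\}$ be a smooth
partition of unity with compact supports in the $B_i$. Consider the
connection $\Gamma_0=\sum\chi_i\Gamma_i$. Over $B_k$ we have
\[
	\eta:=\dbar\Gamma_0
	=\sum_i\chi_i\,\dbar\Gamma_i+\sum_i(\Gamma_i-\Gamma_k)\,\dbar\chi_i
	=\sum_{j=1}^m\eta_j\,d\bar t_j .
\]
On a disc fibre, $F_i$ is a unimodular multiple of $(F_k-q)/(1-\bar qF_k)$,
where $|q|\le\tanh C_{ik}<1$. Thus
$(\Gamma_i-\Gamma_k)\,dz=2\bar q\,dF_k/(1-\bar qF_k)$, and the $L^2$ norm of
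this form on the fibre is bounded independently of $t$. Together with
Proposition \ref{prop:estimate}, this shows that
$t\mapsto\sum_j\int_{U_t}|\eta_j|^2e^{-4\sigma}$ is locally integrable on $T$.
If $\tau$ is a smooth plurisubharmonic exhaustion of $T$ of sufficiently
rapid growth, then
\[
	J:=\sum_{j=1}^m\int_U|\eta_j|^2e^{-\phi}<\infty,
	\qquad\text{where } \phi=4\sigma+\tau+|t|^2 .
\]
In the next two steps we show that every open set $\Omega\Subset U$ carries a
solution of
\begin{equation}\label{eq:dbar}
	\dbar\gamma=\eta,\qquad \int_\Omega|\gamma|^2e^{-\phi}\le C_0J,
\end{equation}
where $C_0$ depends only on $m$.

\smallskip
{\em Step 3: Stein domains which almost contain $\Omega$.} Fix a pseudoconvex
domain $T'\Subset T$ containing $\pi(\overline\Omega)$, and a number
$c>\max_{\overline\Omega}\sigma$. Only finitely many $B_i$ meet
$\overline{T'}$. Let $\B$ be a ball containing the closures of the
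corresponding $B_i'$.

Given an integer $n\ge1$, take $\epsilon$ as in (B). By (A), there is an open
set $G$ with $\capa G<\epsilon$ such that each of the finitely many relevant
functions $u_i$ is finite and continuous on $B_i\setminus G$. Every
convergent sequence in $\overline{T'}\setminus G$ then converges tamely, and
the fibre over its limit is a disc. By Proposition \ref{prop:distance} (b),
the set
\[
	K=\{p\in U:\ \pi(p)\in\overline{T'}\setminus G,\ \ \sigma(p)\le c\}
\]
is relatively compact in $U$. Choose an open set $M\Subset U$ containing
$\overline K\cup\overline\Omega$. By Lemma \ref{lem:strong}, there is a
smooth strongly plurisubharmonic function $\theta$ near $\overline M$ with
$0\le\theta\le1$. Apply (C) with $\omega=\ddb\theta$. For large $k$, the
function $\tilde\sigma=\sigma_k+\epsilon_k\theta$ is smooth and
plurisubharmonic near $\overline M$. It satisfies $\tilde\sigma\ge\sigma$,
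and $\tilde\sigma<c$ on $\overline\Omega$ by compactness.

The compact set
\[
	E=\overline{T'}\cap\pi\big(bM\cap\{\tilde\sigma\le c\}\big)
\]
lies in $G$, because the boundary $bM$ does not meet $K$. By (B), there is a
function $v_n=N^{-1}\log|P|$, with $P$ a polynomial of degree at most $N$,
such that $\max_{\overline\B}v_n=0$ and $v_n<-n$ on $E$. Put
\[
	W_n=\{p\in M:\ \pi(p)\in T',\ \ \tilde\sigma(p)<c,\ \ v_n(\pi(p))>-n\}.
\]
The closure of $W_n$ does not meet $bM$: a common point would lie over $E$,
whereas $v_n\ge-n$ on $\overline W_n$. Note also that $v_n$ is pluriharmonic
on $W_n$. If $\tau'$ is a smooth plurisubharmonic exhaustion of $T'$, then
\[
	\theta+\tau'-\log(c-\tilde\sigma)-\log(n+v_n)
\]
is a smooth strongly plurisubharmonic exhaustion of $W_n$. Hence $W_n$ is
Stein \cite{Gr58}. By construction, it contains $\Omega\cap\{v_n>-n\}$.

Apply (D) on $W_n$ with the K\"ahler form $\omega=\ddb(|t|^2+\theta)$ and the
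weight $\phi+\theta$. The $L^2$ norm of an $(m+1,0)$-form does not depend on
$\omega$. The only antiholomorphic differentials in $\eta$ are the
$d\bar t_j$, and $\omega\ge\ddb|t|^2$. Thus $|\eta|^2_\omega\,dV_\omega$ is
bounded by a dimensional constant times $\sum_j|\eta_j|^2$. As
$0\le\theta\le1$, we obtain $\gamma_n$ with
\begin{equation}\label{eq:gamman}
	\dbar\gamma_n=\eta\ \text{ on } W_n,\qquad
	\int_{W_n}|\gamma_n|^2e^{-\phi}\le C_0J .
\end{equation}

\smallskip
{\em Step 4: Removing the lemniscates.} In this step, $C$ denotes constants
independent of $n$. By the Bernstein--Walsh inequality, the plurisubharmonic
functions $v_n$ are locally uniformly bounded above on $\C^m$. Since
$\max_{\overline\B}v_n=0$, they are bounded in $L^1(\B)$. The function
$e^{v_n/n}$ is subharmonic, and its Laplacian equals
$n^{-2}e^{v_n/n}|\nabla v_n|^2$ where $v_n>-\infty$. Testing this Laplacian
against a fixed cutoff function in $\B$ which equals one on $T'$, we get
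\begin{equation}\label{eq:energy}
	\frac1{n^2}\int_{T'\cap\{v_n>-n\}}|\nabla v_n|^2
	\le C\int_\B\big(1-e^{v_n/n}\big)\le\frac Cn .
\end{equation}
Fix a smooth function $\Lambda:[-\infty,\infty)\to[0,1]$ which equals zero on
$[-\infty,-2/3]$ and one on $[-1/3,\infty)$. Set $\Lambda_n=\Lambda(v_n/n)$.
Then $\Lambda_n\to1$ in measure on $T'$, and $d\Lambda_n\to0$ in $L^2(T')$ by
\eqref{eq:energy}. The form $\Lambda_n\gamma_n$ extends by zero to $\Omega$,
where
\[
	\dbar(\Lambda_n\gamma_n)=\Lambda_n\eta+\dbar\Lambda_n\wedge\gamma_n .
\]
Since $\phi$ is bounded on $\Omega$, the estimate \eqref{eq:gamman} and the
Cauchy--Schwarz inequality show that the right hand side tends to $\eta$ in
$L^1(\Omega)$. Any weak $L^2$ limit of the forms $\Lambda_n\gamma_n$
therefore solves \eqref{eq:dbar}.

\smallskip
{\em Step 5: The developing map.} Let $\Omega$ exhaust $U$ and take another
weak limit. This gives a solution of $\dbar\gamma=\eta$ on $U$. The
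connection $\Gamma=\Gamma_0-\gamma$ satisfies $\dbar\Gamma=0$, so it is
holomorphic.

On each fibre, the nonconstant local solutions of $g_{zz}=\Gamma g_z$ have no
critical points and differ from one another by affine maps of $\C$. The fibre
is simply connected, so they extend to all of it. Over $B_i$, let $g_i$ be
the fibrewise solution with $g_i\circ s_i=0$ and $dg_i(\mathsf v_i)=1$. In a
marked chart we have
\[
	g_i(t,z)=\int_0^z\exp\Big(\int_0^w\Gamma(t,\zeta)\,d\zeta\Big)dw ,
\]
so $g_i$ is holomorphic on $\pi^{-1}(B_i)$. On overlaps,
$g_i=a_{ik}(t)g_k+b_{ik}(t)$ with $a_{ik}$, $b_{ik}$ holomorphic and $a_{ik}$
nowhere zero. Thus the maps $(\pi,g_i)$ define a local biholomorphism from
$U$ to an affine $\C$-bundle over $T$. By Cartan's Theorem B this bundle has
a section, so it is isomorphic to a line bundle.
\end{proof}

\section{The Levi problem for fibrewise immersed families}\label{sec:Levi}

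In this section we prove Theorem \ref{th:Levi}. Since $T$ is a ball, the
given section is part of a marking over $T$, and we use the notation
\eqref{eq:notation}. We regard $U$ as a Riemann domain over $\C^{m+1}$ by
means of $(\pi,g)$.

For $p\in U$ and a nonzero vector $a\in\C^{m+1}$, let
$\delta_a(p)\in(0,\infty]$ be the radius of the largest disc on which the map
$\zeta\mapsto(\pi,g)(p)+\zeta a$ has a lift to $U$ taking $0$ to $p$. We
denote this lift by $p+\zeta a$. The function $\delta_a$ is lower
semicontinuous, and $p+\zeta a$ is holomorphic in $(p,\zeta)$. By Oka's
theorem \cite{Ok53}, $U$ is Stein if $-\log\delta_a$ is plurisubharmonic for
every $a$. Here the constant $-\infty$ counts as plurisubharmonic. We first
treat the vertical direction $\mathbf e=(0,\dots,0,1)$, and write
$\delta=\delta_{\mathbf e}$.

\begin{lemma}\label{lem:continuity}
If $p_j\to p\in U_{t_0}$ and $t_j=\pi(p_j)\to t_0$ tamely, then
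$\delta(p_j)\to\delta(p)$.
\end{lemma}

\begin{proof}
By lower semicontinuity, it is enough to show that $\delta(p)\ge r$ if
$\delta(p_j)\ge r$ for all $j$. The functions
$h_j(\zeta)=f(p_j+\zeta\mathbf e)$ are univalent on $\D_r$ and satisfy
$|h_j|<R(t_j)$. By Lemma \ref{lem:tame}, they converge near $0$ to
$f(p+\zeta\mathbf e)$. By the theorems of Koebe and Vitali, they converge on
$\D_r$ to a nonconstant holomorphic map $h:\D_r\to\D_{R(t_0)}$. The identity
$g(f_{t_0}^{-1}(h(\zeta)))=g(p)+\zeta$ holds near $0$, and hence on $\D_r$.
Thus $f_{t_0}^{-1}\circ h$ is the required lift.
\end{proof}

\begin{lemma}\label{lem:vertical}
The function $-\log\delta$ is plurisubharmonic on $U$.
\end{lemma}

\begin{proof}
We need a standard maximum principle. Let $v\not\equiv-\infty$ be subharmonic
near $\overline\D$, and let $w$ be plurisubharmonic near the compact set
\[
	Q=\{(\xi,\zeta):|\xi|\le1,\ |\zeta|\le e^{v(\xi)}\}.
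\]
Then $w$ attains its maximum on $Q$ over the circle $|\xi|=1$. To see this,
we may assume by decreasing approximation that $v$ is smooth and strongly
subharmonic. If $(\xi_0,\zeta_0)\in Q$ and $|\xi_0|<1$, Taylor's formula
gives a holomorphic polynomial $q$ with $q(\xi_0)=0$ and
$\re q\le v-v(\xi_0)$ near $\xi_0$. The graph of $\zeta_0e^{q}$ lies in $Q$
near $\xi_0$. Hence $w+\epsilon|\xi|^2$ cannot have a maximum at
$(\xi_0,\zeta_0)$ for any $\epsilon>0$, which proves the principle.

We claim that $\epsilon u-\log\delta$ is plurisubharmonic for each
$\epsilon>0$. It is upper semicontinuous. If the claim fails, there are a
holomorphic map $p$ from a neighbourhood of $\overline\D$ to $U$ and a
polynomial $q$ such that, with $v=\epsilon\,u\circ\pi\circ p+\re q$, the
function $v-\log\delta\circ p$ is nonpositive on the unit circle and has a
positive maximum $-\log r_0$ at a point $\xi_0\in\D$. In particular,
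$v(\xi_0)$ is finite, so the fibre through $p(\xi_0)$ is a disc. Also,
$\delta(p(\xi_0))=r_0e^{v(\xi_0)}$ is finite.

For $r<r_0$, the function $w(\xi,\zeta)=\rho(p(\xi)+\zeta\mathbf e)$ is
plurisubharmonic near $\{|\xi|\le1,\ |\zeta|\le re^{v(\xi)}\}$. Since
$r_0<1$, it is defined and bounded on the compact set
$\{|\xi|=1,\ |\zeta|\le r_0e^{v(\xi)}\}$. By the maximum principle,
$\rho(p(\xi_0)+\zeta\mathbf e)$ is bounded for $|\zeta|<\delta(p(\xi_0))$.
This lifted disc is thus relatively compact in its fibre. The lift then
extends to a larger disc, contrary to the definition of $\delta$. The claim
follows.

Letting $\epsilon\to0$, we see that $-\log\delta$ satisfies the submean value
inequality on every small affine disc centred at a point where $u>-\infty$.
Such points are dense in $U$. At each of the other points, $\delta$ is
continuous by Lemma \ref{lem:continuity}. The inequality extends to these
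points by translating the disc and applying Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:Levi}]
Put $\delta_1=\min(1,\delta)$ and consider the metric $\lambda=|dg|/\delta_1$
on the fibres. It is plurisubharmonic by Lemma \ref{lem:vertical}. On each
fibre, $\delta_1$ is positive and $1$-Lipschitz with respect to $|dg|$. Hence
$\delta_1$ is bounded away from zero along any path of finite
$\lambda$-length. Such a path also has finite $|dg|$-length, so it eventually
stays in a compact lifted disc. Thus $\lambda$ is complete on every fibre,
including the planes. By Lemma \ref{lem:continuity}, it is admissible. Let
$\tau$ be a smooth plurisubharmonic exhaustion of $T$. By Proposition
\ref{prop:distance} (a), the function $\Psi=\rho_\lambda+\tau$ is
plurisubharmonic on $U$.

Suppose that $-\log\delta_a$ is not plurisubharmonic for some $a$. Then there
are a holomorphic map $p$ from a neighbourhood of $\overline\D$ to $U$ and a
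polynomial $q$ such that $|e^{-q}|\,\delta_a\circ p$ is at least one on the
unit circle and has a minimum $r_0<1$ at a point $\xi_0\in\D$. For
$|\zeta|<r_0$, the function
$\xi\mapsto\Psi\big(p(\xi)+\zeta e^{q(\xi)}a\big)$ is subharmonic near
$\overline\D$. Its values on the unit circle are bounded above independently
of $\zeta$. Consequently, $\Psi$ is bounded above on the lifted disc
\[
	h(\zeta)=p(\xi_0)+\zeta a,\qquad |\zeta|<r:=\delta_a(p(\xi_0))<\infty .
\]
In particular, the affine map $t(\zeta)=\pi(h(\zeta))$ takes $\overline\D_r$
into $T$, and $\rho_\lambda\circ h$ is bounded.

Let $|\zeta_0|=r$. The function $u(t(\zeta))$ is subharmonic or identically
$-\infty$ near $\zeta_0$, and the disc $\D_r$ is not thin at $\zeta_0$. Hence
there are points $\zeta_j\in\D_r$ converging to $\zeta_0$ such that
$t(\zeta_j)\to t(\zeta_0)$ tamely. By Proposition \ref{prop:distance} (b), a
subsequence of $h(\zeta_j)$ converges in $U$. The local inverse of $(\pi,g)$
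at the limit point gives a lift over a small disc around $\zeta_0$. This lift
agrees with $h$ at some $\zeta_j$, and therefore on the whole intersection of
the small disc with $\D_r$.

Thus $h$ extends across every boundary point of $\D_r$. By the uniqueness of
lifts, these extensions define a lift on a larger disc, contrary to the
definition of $r$. It follows that $-\log\delta_a$ is plurisubharmonic for
every $a$, and $U$ is Stein by Oka's theorem.
\end{proof}

\end{document}
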